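# Christoffel functions and bulk universality without the Szegő condition, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pointwise asymptotics and the scaling limit of the Christoffel–Darboux kernel of every regular measure on a compact subset of $\mathbb R^d$ or of a real algebraic variety. The result holds at almost every point where the density is positive. No Szegő condition is assumed, and the support may be nonconvex or have empty interior. On the real line we also remove regularity. In particular, the Máté–Nevai–Totik theorem holds for every almost everywhere positive weight. We also obtain the limit proposed by Avila, Last and Simon, a conjecture of Berman and Ortega-Cerdà, and the conjecture of Lasserre and Slot for Lipschitz and semialgebraic domains.

## 1. Introduction

### 1.1. Previous results

Let $\mu$ be a compactly supported measure on $\mathbb R^d$, and let $f$ be the density of its absolutely continuous part. Let $K_n$ be the reproducing kernel in $L^2(\mu)$ of the polynomials of degree at most $n$. The basic question about Christoffel functions is whether
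$$n^{-d}K_n(x,x)\to\rho(x)/f(x),$$
where $\rho$ is the equilibrium density of the support.

**One variable.** Máté, Nevai and Totik [MNT] proved almost everywhere convergence on the circle under Szegő's condition $\log f\in L^1$. Totik [T1] treated regular measures on compact subsets of $\mathbb R$, on intervals where $\log f$ is integrable. Sine kernel universality holds under the same hypotheses [L1, T2]. The question whether $f>0$ a.e. suffices is recorded in [S2, §17].

Avila, Last and Simon [ALS, (1.19)] proposed that the limit should hold a.e. on $\{f>0\}$ whenever the zeros of the orthogonal polynomials have a limiting distribution, with $\rho$ its density. They proved this for almost every member of an ergodic family. Eichinger, Lukić and Simanek [ELS] proved universality for general measures at the implicit scale $1/K_n(x,x)$. Their theorem does not determine that scale.

**Several variables.** Weak convergence is due to Berman, Boucksom and Witt Nyström [BBW]. Pointwise limits on balls, cubes and simplices are due to Bos, Xu, and Kroó and Lubinsky; see [KL]. The strongest pointwise result I know is Huang's [Hu]. It gives a Paley–Wiener scaling limit for total degree on centrally symmetric convex bodies, for Bernstein–Markov measures with a locally continuous positive density.

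Berman and Ortega-Cerdà [BO, §1.7] conjectured almost everywhere convergence on compact real algebraic manifolds and on convex domains, and posed the universality problem. Lasserre and Slot [LS, §3.1] conjectured the corresponding limit for coordinate-wise degree.

### 1.2. Setting

Let $X\subset\mathbb C^m$ be an irreducible algebraic variety of dimension $d\ge1$, defined by real polynomials, and put $M=X_{\rm reg}\cap\mathbb R^m$. The main example is $X=\mathbb C^d$.

Near a point of $M$, the variety is a holomorphic graph over $d$ of the coordinates. We call these coordinates a *chart* and write them as $z=t+iy$, so that $M=\{y=0\}$. Local statements refer to a chart. Densities and "a.e." on $M$ refer to Lebesgue measure $\lambda$ on $\mathbb R^d\subset\mathbb C^d$.

Throughout, $\mu$ is a probability measure with compact support $E\subset X\cap\mathbb R^m$. Its absolutely continuous part on $M$ is nonzero and has density $f$. Its singular part is arbitrary. Let $\mathcal P_n$ be the space of restrictions to $X$ of polynomials of degree at most $n$. For an orthonormal basis $(P_j)$ of $\mathcal P_n\subset L^2(\mu)$, put
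$$K_n(z,w)=\sum_jP_j(z)\overline{P_j(w)},\qquad K_n(z)=K_n(z,z)=\max_{p\in\mathcal P_n,\ \|p\|_\mu\le1}|p(z)|^2 .$$

The extremal function of $E$ is
$$V=V_E=\sup\{\tfrac1n\log|p|:\ n\ge1,\ \deg p\le n,\ |p|\le1\text{ on }E\}.$$
Its upper semicontinuous regularization $V^*$ on $X_{\rm reg}$ is plurisubharmonic (psh). Set
$$\operatorname{MA}(u)=\frac1{d!}\Big(\frac i\pi\partial\bar\partial u\Big)^d.$$
Up to normalization, $\operatorname{MA}(V^*)$ is the equilibrium measure of $E$. Let $\rho$ be the density of its absolutely continuous part with respect to $\lambda$.

We call $\mu$ *regular* if $\limsup_n\frac1{2n}\log K_n\le V^*$ on $X_{\rm reg}$. For $X=\mathbb C$ this is Stahl–Totik regularity [ST]. It always follows from the Bernstein–Markov property $\sup_EK_n=e^{o(n)}$.

For a convex body $\Omega=-\Omega\subset\mathbb R^d$, let $PW_\Omega$ be the space of $L^2$ functions with spectrum in $\Omega$. Its reproducing kernel is
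$$\mathcal K_\Omega(z,w)=(2\pi)^{-d}\int_\Omega e^{i\xi\cdot(z-\bar w)}\,d\xi .$$

### 1.3. Results

**Theorem 1.** *For a.e. $x\in E\cap M$ there is a symmetric convex body $\Omega_x$, with support function $h_x$, such that as $z\to0$*
$$V(x+z)=h_x(y)+o(|z|),\qquad V^*(x+z)=h_x(y)+o(|z|),\qquad \rho(x)=\frac{|\Omega_x|}{(2\pi)^d}.\tag{1}$$
*If $\mu$ is regular, then for a.e. $x$ with $f(x)>0$,*
$$n^{-d}K_n\Big(x+\frac zn,\,x+\frac wn\Big)\longrightarrow\frac{\mathcal K_{\Omega_x}(z,w)}{f(x)}\tag{2}$$
*locally uniformly in $z,w\in\mathbb C^d$. In particular, $n^{-d}K_n(x)\to\rho(x)/f(x)$.*

*For every $\mu$, regular or not, $K_n(x)\asymp n^d$ at a.e. $x$ with $f(x)>0$.*

**Theorem 2.** *Let $\mu$ be regular. Suppose that $\mu=f\lambda$ on an open set $O\subset M$, where $f$ is continuous and positive, and that $V$ is continuous near $O$ in $X$. Then $\Omega_x$ exists at every $x\in O$ and depends continuously on $x$. Formula (1) holds throughout $O$ for the continuous version of $\rho$, and (2) holds locally uniformly in $x\in O$.*

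**Theorem 3.** *Let $\mu$ be any compactly supported probability measure on $\mathbb R$ with nonzero absolutely continuous part. Suppose that the normalized zero counting measures of its orthogonal polynomials converge weakly to $\nu$ along a sequence $\mathcal N\subset\mathbb N$. Then*
$$\lim_{n\in\mathcal N}\frac{K_n(x)}n=\frac{\nu'(x)}{f(x)}\qquad\text{for a.e. }x\text{ with }f(x)>0,$$
*where $\nu'$ is the density of the absolutely continuous part of $\nu$.*

Theorem 3 is the limit proposed in [ALS]. The hypotheses of Theorems 1 and 2 are automatic in the usual settings.

**Corollary 4.** *Suppose that $E\subset M$ either has positive upper Lebesgue density at each of its points, or is semialgebraic and equal to the closure of its interior in $M$. If $f>0$ a.e. on $E$, then $\mu$ is regular and $V$ is continuous on $X_{\rm reg}$. Consequently:*

*(a) If $\mu=w\,d\theta/2\pi+\mu_s$ on the unit circle and $w>0$ a.e., then its orthonormal polynomials satisfy $\frac1n\sum_{k<n}|\varphi_k|^2\to1/w$ a.e.*

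*(b) For a volume form on a compact real algebraic manifold, and for Lebesgue measure on any convex body or bounded Lipschitz domain, (2) holds locally uniformly in the interior. This proves the conjecture of [BO] and solves their universality problem in the bulk.*

*(c) Let $E\subset\mathbb R^d$ be as above, and let $\mu=f\lambda$ with $f$ continuous and positive on $E$. Let $\Lambda^\mu_{\otimes n}$ be the diagonal kernel for polynomials of degree at most $n$ in each variable. Then*
$$(n+1)^{-d}\Lambda^\mu_{\otimes n}\to\rho_\otimes/f$$
*locally uniformly in $\operatorname{int}E$, where $\rho_\otimes$ is positive, continuous and depends only on $E$.*

Part (c) is the Lasserre–Slot conjecture for these sets. They state it without a hypothesis on the boundary. For arbitrary compact sets we obtain it almost everywhere, provided $\mu$ is regular.

The proof has two main ingredients. Proposition 5 passes from macroscopic growth bounds to the scale $1/n$ using only an $L^2$ bound on a measurable set; it replaces the Szegő function. The second is (1), whose density formula was known for convex bodies [BT2, BLMR].

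The use of limiting entire functions goes back to Lubinsky [L2] and also appears in [Hu]. Gaussian cutoffs and $\bar\partial$-estimates were used for lower bounds on $K_n$ in [BO].

## 2. Standard facts

Write $B(x,r)$ for complex balls and $D(x,r)$ for real balls. A seminorm $h$ on $\mathbb R^d$ is regarded as the psh function $h(\operatorname{Im}z)$. For real $x$ put $u_{x,r}(z)=u(x+rz)/r$. Then $\operatorname{MA}(u_{x,r})(A)=r^{-d}\operatorname{MA}(u)(x+rA)$.

We use the following facts about locally bounded psh functions; see [BT1], [De, III.3] and [K].

* $\operatorname{MA}$ is weakly continuous under locally uniform limits and under almost everywhere increasing limits.
* For a test function $\chi$, we have $|\int\chi\,(\operatorname{MA}(u)-\operatorname{MA}(v))|\le C\sup|u-v|$, where $C$ depends on $\chi$ and on bounds for $u,v$.
* If $g$ is continuous, the mixed measure $\operatorname{MA}(u,g,\dots,g)$ is weakly continuous in $u\in L^1_{\rm loc}$.
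* The Chern–Levine–Nirenberg inequality holds: $\int_{B(0,1)}|v|\operatorname{MA}(u)\le C_u\|v\|_{L^1(B(0,2))}$.

If $h$ is the support function of $\Omega$, the relation between the real and complex Monge–Ampère operators gives
$$\operatorname{MA}(h)=(2\pi)^{-d}|\Omega|\,\lambda.\tag{3}$$
By polarization, mixed measures of support functions are given by mixed volumes. It also follows that pluripolar sets are $\lambda$-null.

By Sadullaev's theorem [Sa], $V_{E_0}\le\log^+|Z|+C$ on $X$ whenever the compact set $E_0$ is not pluripolar in $X$. Here $Z$ is the ambient coordinate. The Siciak–Zaharjuta theorem [K, Theorem 5.1.7] says that a psh function $u\le\log^+|Z|+C$ on $\mathbb C^m$ with $u\le0$ on $E$ satisfies $u\le V$.

The function $V$ is lower semicontinuous and invariant under conjugation. It equals $V^*$ off a pluripolar subset of $X_{\rm reg}$, so $V^*=0$ a.e. on $E\cap M$. Chebyshev polynomials in single coordinates give $V\ge c|y|$ locally in a chart.

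Finally, $\int K_n\,d\mu\le(n+1)^m$, so $\sum_n n^{-m-2}K_n$ is $\mu$-integrable. Hence
$$K_n(x)=O(n^{m+2})\quad\text{for a.e. }x\text{ with }f(x)>0.\tag{4}$$
This bound is uniform on some compact $E_0$ of positive Lebesgue measure, so $1\le K_n\le Cn^{m+2}e^{2nV_{E_0}}$. Thus **the functions $\frac1{2n}\log K_n$ are locally uniformly bounded** on $X$.

## 3. A Phragmén–Lindelöf inequality for measurable sets

**Proposition 5.** *Let $F\subset\mathbb R^d$ be measurable. For a.e. $x\in F$ there are $R_0>0$ and a function $\eta$, with $\eta(R)\to0$ as $R\to0$, such that the following holds. If $0<8r\le R\le R_0$, if $u\ge0$ is bounded and psh on $B=B(x,R)$, and if $h$ is a seminorm, then*
$$\frac1r\operatorname*{avg}_{B(x,r)}(u-h)^+\le\frac CR\sup_B(u-h)^++\frac{\eta(R)}R\sup_Bu+Cr^{-1-d/2}\|u\|_{L^2(F\cap B)}.\tag{5}$$
*Here $C$ depends only on $d$. For all $x$ near an interior point of $F$, one can take $\eta=0$ and a common $R_0$.*

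**Proof.** *Step 1: reduction to real points.* Let $z=t+iy\in B(x,R/8)$ with $y\ne0$, and put $e=y/|y|$. The function $\zeta\mapsto u(t+\zeta e)-h(e)\operatorname{Im}\zeta$ is subharmonic on the upper half-disc of radius $R/4$. Seen from $i|y|$, the arc has harmonic measure at most $C|y|/R$. On the diameter, harmonic measure is dominated by the Poisson kernel of the half-plane. Therefore
$$u(z)-h(y)\le\frac{C|y|}R\sup_B(u-h)^++\frac1\pi\int_{|sy|<R/4}\frac{u(t+sy)}{1+s^2}\,ds.\tag{6}$$

Put $\langle s\rangle=\sqrt{1+s^2}$. If $z$ is uniformly distributed in $B(x,r)$, then $t+sy$ lies in $D(x,r\langle s\rangle)$ and has density at most $C(r\langle s\rangle)^{-d}$. Averaging (6) and integrating in $s$ gives
$$\frac1r\operatorname*{avg}_{B(x,r)}(u-h)^+\le\frac CR\sup_B(u-h)^++CI,\qquad I=\int_{D(x,R/2)}\frac{u(t)\,dt}{\delta(t)^{d+1}},\tag{7}$$
where $\delta(t)=\max(r,|t-x|)$.

The integral $I$ decreases as $r$ increases. Apply (7) with $h=0$ at all radii in $[r,R/8]$ and use the submean inequality. This yields
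$$\Theta:=\sup_{r\le s\le R}\frac1s\sup_{B(x,s)}u\le\frac CR\sup_Bu+CI.\tag{8}$$
(For $s>R/16$ the bound is trivial.)

*Step 2: a two-constants inequality.* Let $v\le0$ be psh on $B(0,4)$ and let $z\in B(0,1)$. By (3), the Chern–Levine–Nirenberg inequality, and the submean inequality on $B(z,3)$,
$$\int_{D(0,1)}|v|\,d\lambda\le C\|v\|_{L^1(B(0,2))}\le C|v(z)|.$$
For real $t$ write $S(s)=\sup_{B(t,s)}u$. Rescaling and taking $v=u-S(4s)$, we obtain $\gamma=\gamma(d)>0$ such that
$$S(s)\le\big(1-\gamma s^{-d}|F\cap D(t,s)|\big)S(4s)+\gamma s^{-d}\int_{F\cap D(t,s)}u\,d\lambda.\tag{9}$$

*Step 3: the holes of $F$.* By the density theorem, $F$ is, up to a null set, a countable union of compact sets $F_0$ with the following property. For some $r_0>0$, the set $F$ fills at least half of every real ball of radius at most $r_0$ centred in $F_0$.

Fix such an $F_0$, let $x\in F_0$ and $R\le r_0$, and put $\ell(t)=\operatorname{dist}(t,F_0)$. Let $\mathcal M$ be the Hardy–Littlewood maximal function of $u1_{F\cap B}$ on $\mathbb R^d$.

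Let $t\in D(x,R/2)$ and $2\ell(t)\le s\le\delta(t)/4$. Then $D(t,s)$ contains a ball of radius $s/2$ centred in $F_0$. So (9) gives
$$S(s)\le4^{-\alpha}S(4s)+C\mathcal M(t),\qquad\alpha=\alpha(d)>0.$$
Since $B(t,\delta(t))\subset B(x,2\delta(t))$, we have $S(\delta(t))\le2\delta(t)\Theta$. Iterate along $s=4^{-k}\delta(t)$ as long as $s\ge2\ell(t)$. The result is
$$u(t)\le C\,\Theta\,\ell(t)^\alpha\delta(t)^{1-\alpha}+C\mathcal M(t).$$
By Cauchy–Schwarz and the maximal theorem,
$$I\le C\,\Theta\,J(R)+Cr^{-1-d/2}\|u\|_{L^2(F\cap B)},\qquad J(R)=\int_{D(x,R)}\frac{\ell(t)^\alpha\,dt}{|t-x|^{d+\alpha}}.\tag{10}$$

The integral $J$ is the classical Marcinkiewicz integral. It is finite for a.e. $x\in F_0$, by Fubini's theorem and the bound $\int_{F_0}|t-x|^{-d-\alpha}dx\le C\ell(t)^{-\alpha}$ for $t\notin F_0$. At such $x$ we have $J(R)\to0$ as $R\to0$.

Insert (8) into (10). For small $R$ the term $CJ(R)I$ is absorbed into the left side. Then (7) gives (5) with $\eta=CJ$. Near an interior point of $F$, take $F_0$ to be a closed ball; then $J(R)=0$ for small $R$. ∎

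We will also use the following consequence of (6). A nonnegative psh function that vanishes at real points is locally at most $C|y|$, with $C$ controlled by its supremum.

## 4. From local functions to polynomials

By Lindelöf's lemma there are continuous functions $\phi_j\uparrow V$ on $\mathbb C^m$, each a finite maximum of functions from the definition of $V$. We take them nonnegative and invariant under conjugation. They vanish on $E$.

**Lemma 6.** *Let $B$ be a ball whose closure lies in a chart.*

*(a) If $w$ is psh near $\bar B$, $w\le V$ on $\partial B$, and $w\le0$ on $E\cap B$, then $w\le V$ in $B$.*

*(b) Let entire functions $G_n$ on $\mathbb C^d$ converge locally uniformly to $G$, with $\operatorname{Re}G<V$ on $\partial B$. For any integers $k_n\to\infty$ there are $q_n\in\mathcal P_{k_n}$ such that $q_n-1_Be^{k_nG_n}\to0$ uniformly on a neighbourhood of $E$ in $X$.*

**Proof.** In (a), subtracting a small constant, we may assume $w<V$ on $\partial B$. In (b), put $w=\operatorname{Re}G$. By compactness, $w<\phi_j$ on $\partial B$ for some $j$.

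Write $X$ locally as $z'=\Phi(z)$. Consider the tube $T=\{(z,z'):z\in B,\ |z'-\Phi(z)|<\tau\}$, and extend $w$ independently of $z'$. For small $\tau$, the set $X\cap\partial T$ is the graph over $\partial B$. Let $P$ be a vector of polynomials of degree at most $l$ defining $X$. For a large constant $N$, the function
$$\phi=\max\big(\phi_j,\ N+\tfrac1l\log|P|\big)$$
satisfies $w<\phi$ on all of $\partial T$. It is continuous and psh, vanishes on $E$, and is at most $\log^+|Z|+C$. (If $X=\mathbb C^m$, take $T=B$ and $\phi=\phi_j$.)

(a) Apply the Siciak–Zaharjuta theorem to the function equal to $\max(w,\phi)$ in $T$ and to $\phi$ elsewhere.

(b) Write $k=k_n$. For some $c>0$ and all large $n$, we have $\operatorname{Re}G_n\le\phi-3c$ on a fixed neighbourhood of $\partial T$. Choose $\chi\in C_c^\infty(T)$ equal to $1$ on the rest of $T$. Hörmander's theorem [H, Theorem 4.4.2] gives a solution of $\bar\partial u=e^{kG_n}\bar\partial\chi$ with
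$$\int_{\mathbb C^m}|u|^2e^{-2k\phi}(1+|Z|^2)^{-2}\le\int_{\mathbb C^m}|e^{kG_n}\bar\partial\chi|^2e^{-2k\phi}\le Ce^{-6ck}.$$
The function $q_n=\chi e^{kG_n}-u$ is entire, and $|q_n|^2|Z|^{-2k-4}$ is integrable at infinity. Hence it is a polynomial of degree at most $k$.

On a fixed bounded neighbourhood of $E$ we have $\phi\le c$. There $\|u\|_{L^2}$, $\sup|\bar\partial u|$ and $\sup|(1_T-\chi)e^{kG_n}|$ are all $O(e^{-2ck})$. The interior estimate $|u|\le C(\|u\|_{L^2}+\sup|\bar\partial u|)$ finishes the proof. ∎

## 5. The extremal function at real points

Below, $*\chi$ denotes convolution in the real variable $t$ with a function $0\le\chi\in C_c^\infty(\mathbb R^d)$ of integral one.

**Lemma 7.** *Let $u\ge0$ be psh and invariant under conjugation, and let $u=0$ a.e. on a measurable set $F\subset\mathbb R^d$. For a.e. $x\in F$ there is a seminorm $h$ such that, as $r\to0$, we have $u_{x,r}\to h$ in $L^1_{\rm loc}(\mathbb C^d)$ and $u_{x,r}*\chi\to h$ locally uniformly. Moreover, $u(x+z)\le h(y)+o(|z|)$.*

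**Proof.** For a unit vector $e\in\mathbb R^d$, consider $u(t+ise)$ as a function of $(t,s)\in\mathbb R^{d+1}$. It is subharmonic along complex lines parallel to $e$. So, with $\Delta_e=(e\cdot\nabla_t)^2+\partial_s^2$, the distribution $\Delta_eu$ is a positive measure. Differentiate this measure with respect to $\lambda$, carried by $\{s=0\}$. The Lebesgue–Besicovitch theorem gives, for a.e. $x$, a constant $c_e$ such that
$$\Delta_eu_{x,r}\to2c_e\lambda.$$
Fix a density point $x$ of $F$ at which Proposition 5 applies and this convergence holds for a countable dense set of directions $e$.

By (5) with $h=0$, we have $u(x+z)\le C|z|$ near $z=0$. So the family $u_{x,r}$ is locally bounded as $r\to0$. Let $v$ be a psh $L^1_{\rm loc}$ limit along a sequence $r\to0$.

The functions $u_{x,r}*\chi$ have locally uniformly bounded $t$-derivatives of each order. Every psh function satisfies $D_t^2+D_y^2\ge0$, so they are also locally uniformly semiconvex in $y$. They are therefore locally equi-Lipschitz, and converge locally uniformly to $w=v*\chi$. Since $x$ is a density point of $F$, we have $w=0$ on $\mathbb R^d$.

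For our directions $e$ we have $\Delta_ew=2c_e\lambda$. Thus, for every real $t$, the function $\zeta\mapsto w(t+\zeta e)-c_e|\operatorname{Im}\zeta|$ is harmonic on $\mathbb C$. It vanishes on $\mathbb R$ and is invariant under conjugation, so it is zero by reflection.

By continuity, $w=h(y)$ for an even homogeneous function $h$ determined by the numbers $c_e$. It does not depend on $\chi$ or on the sequence. Hence $v=h$, and $h$ is convex because it is psh. The last assertion follows from Hartogs' lemma. ∎

The next lemma combines Walsh's classical translation argument with a barrier that makes the error multiplicative.

**Lemma 8.** *Let $W$ be psh near the closed unit ball $\bar B$, invariant under conjugation, zero at real points, and continuous at each point of $\partial B$. Assume that $W\ge c|y|$ for some $c>0$, and that*

$(\ast)$ *every $w$ that is psh near $\bar B$, with $w\le W$ on $\partial B$ and $w\le0$ on $D(0,1)$, satisfies $w\le W$ in $B$.*

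*Then there are symmetric convex bodies $\Omega_t$, depending continuously on $t$ for $|t|\le\frac12$, whose support functions satisfy $W(t+iy)=h_t(y)+o(|y|)$ uniformly in $t$. On $B(0,\frac12)$,*
$$\operatorname{MA}(W)=(2\pi)^{-d}|\Omega_t|\,\lambda .$$

**Proof.** For real $a$ put $\omega(a)=\sup_{z\in\partial B}|W(z+a)-W(z)|$ and $\theta=32\,\omega(a)/c$. Both tend to zero with $a$; assume $\theta<1$. For real $x$ with $|x|\le\frac34$, consider
$$w(z)=(1-\theta)W(z+a)+\frac{c\theta}2\big(|y|^2-|t-x|^2\big).$$
The second term is pluriharmonic, and $w\le0$ at real points. On $\partial B$ we have
$$|y|^2-|t-x|^2=2|y|^2-|z-x|^2\le2|y|-\tfrac1{16},$$
so $w\le(1-\theta)W+\omega(a)+c\theta|y|-c\theta/32\le W$ there. Apply $(\ast)$ and evaluate at $z=x+iy$:
$$(1-\theta)\,W(x+a+iy)\le W(x+iy).$$

Locally $W\le C|y|$, by (6). Hence the functions $x\mapsto W(x+iry)/r$, for small $r$ and $|y|\le1$, are equicontinuous on $D(0,\frac34)$. In particular, $W_{x,r}(iy)-(W_{x,r}*\chi)(iy)\to0$ uniformly for $|y|\le1$.

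By Lemma 7, $W(x+iry)/r$ therefore converges to a seminorm $h_x(y)\ge c|y|$, uniformly for $|y|\le1$, for a dense set of $x$. Equicontinuity makes the convergence uniform for $|x|\le\frac12$, and the limit continuous.

By $(\ast)$, $W$ is maximal in $B\setminus\mathbb R^d$, so $\operatorname{MA}(W)$ is carried by the real points. At every $x\in D(0,\frac12)$ we now have $W_{x,r}\to h_x$ locally uniformly. By (3), the derivative of $\operatorname{MA}(W)$ with respect to $\lambda$ at $x$ is $(2\pi)^{-d}|\Omega_x|$. A measure on $\mathbb R^d$ with a finite derivative everywhere is absolutely continuous. ∎

**Proposition 9.** *Formula (1) holds for a.e. $x\in E\cap M$.*

**Proof.** For every real point $t$ of a chart define
$$A_t=\{\xi\in\mathbb R^d:\ V(t+z)\ge\xi\cdot\operatorname{Im}z-o(|z|)\text{ as }z\to0\}.$$
This set is closed, convex and symmetric, and contains $D(0,c)$. Since $V$ is lower semicontinuous, $\{(t,\xi):\xi\in A_t\}$ is Borel. So $t\mapsto|A_t|\in(0,\infty]$ is measurable.

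Write $v_r=(V^*)_{x,r}$. Almost every $x\in E$ in the chart has the following three properties.

* Lemma 7 applies to $V^*$ at $x$. Call the seminorm $h$, and let $\Omega$ be the convex set with support function $h$.
* $\operatorname{MA}(v_r)\to\rho(x)\lambda$ weakly.
* $x$ is a Lebesgue point of $\min(|A_t|,N)$ for every $N\in\mathbb N$.

Fix such an $x$. Put $A=A_x$ and let $g$ be its support function. Then $A\subset\Omega$ by Lemma 7. Approximating $A$ by finite subsets gives
$$g-o(1)\le V_{x,r}\le v_r\le h+o(1)\quad\text{locally uniformly as }r\to0.\tag{11}$$

We shall prove
$$\mathcal V(\Omega,A,\dots,A)\ \le\ (2\pi)^d\rho(x)\ \le\ |A|,\tag{12}$$
where $\mathcal V$ is the mixed volume. Minkowski's inequality $\mathcal V(\Omega,A,\dots,A)^d\ge|\Omega||A|^{d-1}$ then gives $|\Omega|\le|A|$. Hence $A=\Omega$, and (11) and (12) give (1).

*The right inequality in (12).* Fix a small $r$ and put $\varepsilon_r=\sup_{D(0,2)}v_r$. By (11), $\varepsilon_r\to0$. On $B(0,2)$ define
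$$\psi_j=\max\big((\phi_j)_{x,r}-\varepsilon_r,\ c|y|\big).$$
These functions are continuous and psh, vanish at real points, and are at most $V_{x,r}$. Let $W_j$ be the upper regularization of the supremum of all psh $w$ on $B(0,2)$ such that $w\le\psi_j$ outside $B(0,1)$ and $w\le0$ on $D(0,2)$.

The function $W_j$ lies between $\psi_j$ and the Poisson modification of $\psi_j$ in the unit ball. So it equals $\psi_j$ outside that ball and is continuous at points of the unit sphere. Applying (6) to the positive parts of the competitors shows that $W_j=0$ on $D(0,2)$. It also shows that $W_j\le C_1|y|$ near $\bar D(0,1)$, with $C_1$ independent of $j$ and $r$. Property $(\ast)$ follows by using $\max(w-\varepsilon,W_j)$, extended by $W_j$, as a competitor.

Lemma 8 therefore applies to $W_j$ and gives bodies $\Omega^j_t$. By Lemma 6(a), $W_j\le V_{x,r}$. Hence
$$\Omega_t^j\subset A_{x+rt}\cap\bar D(0,C_1).$$
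Fix an integer $N\ge|D(0,C_1)|$ and a test function $\chi\ge0$ on $B(0,\frac12)$. Then
$$\int\chi\operatorname{MA}(W_j)\le(2\pi)^{-d}\int_{\mathbb R^d}\chi(t)\min(|A_{x+rt}|,N)\,dt.$$

As $j\to\infty$, the $W_j$ increase almost everywhere to a psh function lying between $v_r-\varepsilon_r$ and $v_r$. So the same inequality holds for $\operatorname{MA}(v_r)$, with an error $O(\varepsilon_r)$. Letting $r\to0$ gives $\rho(x)\le(2\pi)^{-d}|A|$.

*The left inequality in (12).* We use a comparison in the spirit of [BT2]. Fix $0<\varepsilon<1$, and choose $\theta>0$ with $2\theta|y|^2\le\varepsilon g(y)$ for $|y|\le2$. Put
$$\psi=(1-\varepsilon)g+\theta(1-|t|^2+|y|^2),\qquad w_r=\max(v_r,\psi).$$
On the sphere $|z|=1+\varepsilon$ we have $\psi\le g-\theta(|z|^2-1)<g$. On $\bar D(0,1-\varepsilon)$ we have $\psi>0=h$. So by (11), for small $r$, we have $w_r=v_r$ near that sphere, and $w_r=\psi$ on a fixed complex neighbourhood $Y\subset B(0,1)$ of $\bar D(0,1-\varepsilon)$.

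The function $\psi-(1-\varepsilon)g$ is pluriharmonic. Stokes' theorem and positivity give
$$\int_{B(0,1+\varepsilon)}\operatorname{MA}(v_r)=\int_{B(0,1+\varepsilon)}\operatorname{MA}(v_r,w_r,\dots,w_r)\ge(1-\varepsilon)^{d-1}\int_Y\operatorname{MA}(v_r,g,\dots,g).$$
Let $r\to0$. Since $v_r\to h$ in $L^1_{\rm loc}$, we obtain
$$(1+\varepsilon)^d\rho(x)\ge(1-\varepsilon)^{2d-1}(2\pi)^{-d}\,\mathcal V(\Omega,A,\dots,A).$$
Now let $\varepsilon\to0$. ∎

## 6. Proof of Theorems 1 and 2

Let $f(x)>0$. Call a sequence of real points $x_n\to x$ *admissible* if the following hold for large $n$.

1. $\mu(D(x_n,r))\le Cr^d$ uniformly in $n$ and small $r$, and the measures $n^d\mu(x_n+\cdot/n)$ converge vaguely to $f(x)\lambda$.
2. For some $\kappa>0$, Proposition 5 holds at each $x_n$ for $F=\{f>\kappa\}$, with common $R_0$ and $\eta$.

The constant sequence is admissible for a.e. $x$ with $f(x)>0$. In Theorem 2, every sequence converging to a point of $O$ is admissible.

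Fix an admissible sequence and write
$$T_np(z)=n^{-d/2}p(x_n+z/n),\qquad\widetilde K_n(z,w)=n^{-d}K_n(x_n+z/n,\,x_n+w/n).$$
Let $\Omega$ be a symmetric convex body with support function $h$.

**Lemma 10 (upper bound).** *The functions $\widetilde K_n$ are locally uniformly bounded. Suppose in addition that, along a sequence $\mathcal N$,*
$$\limsup_{n\in\mathcal N}\frac1{2n}\log K_n(x+z)\le h(y)+o(|z|)\qquad(z\to0).$$
*Then $\limsup_{n\in\mathcal N}\widetilde K_n(z,z)\le\mathcal K_\Omega(z,z)/f(x)$ for all $z\in\mathbb C^d$.*

**Proof.** Let $p_n\in\mathcal P_n$ with $\|p_n\|_\mu\le1$, and put
$$u_n=\frac1n\log^+\big(n^{-d/2}|p_n|\big)\le\frac1{2n}\log K_n .$$
Since $\log^+s\le s$, we have $\|u_n\|_{L^2(F)}\le\kappa^{-1/2}n^{-1-d/2}$. So (5), with $r=L/n$, reads
$$\frac1L\operatorname*{avg}_{B(0,L)}\big(\log^+|T_np_n|-h\big)^+\le\frac CR\sup_{B(x_n,R)}(u_n-h)^++\frac{\eta(R)}R\sup_{B(x_n,R)}u_n+C_\kappa L^{-1-d/2}.\tag{13}$$
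The $u_n$ are locally uniformly bounded. Use (13) with $R$ fixed and with $0$ in place of $h$. By the submean inequality, $T_np_n$ is locally bounded, uniformly in the choice of $p_n$. This proves the first assertion.

Let $\Psi$ be a locally uniform limit of $T_np_n$ along a subsequence of $\mathcal N$. Vague convergence gives $f(x)\|\Psi\|_{L^2(\mathbb R^d)}^2\le1$.

By the hypothesis and Hartogs' lemma, the two suprema in (13) have upper limits $o(R)$ and $O(R)$, respectively, as $n\to\infty$. Let $n\to\infty$ and then $R\to0$. For every $L$ we get
$$\operatorname*{avg}_{B(0,L)}(\log^+|\Psi|-h)^+\le C_\kappa L^{-d/2}.$$
The submean inequality on $B(z,\varepsilon|z|)$ now gives $\log|\Psi(z)|\le h(y)+C\varepsilon|z|+C_\varepsilon$ for every $\varepsilon\in(0,1)$. By the Paley–Wiener theorem for convex bodies [SW, III.4.9], $\Psi\in PW_\Omega$. Hence
$$|\Psi(z)|^2\le\mathcal K_\Omega(z,z)/f(x).$$
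To conclude, choose $p_n$ extremal for the point $x_n+z/n$. ∎

**Lemma 11 (lower bound).** *If $V(x+z)\ge h(y)-o(|z|)$, then $\liminf_n\widetilde K_n(z,z)\ge\mathcal K_\Omega(z,z)/f(x)$ for all $z\in\mathbb C^d$.*

**Proof.** Fix $0<\varepsilon<1$.

*Plane waves.* Let $\xi\in\operatorname{int}\Omega$, and choose $\theta>0$ with $\xi\cdot y\le h(y)-2\theta|y|$ for all $y$. Put
$$G(x+z)=-i\xi\cdot z-\frac\theta r\sum_jz_j^2 .$$
On $|z|=r$ we have $\operatorname{Re}G=\xi\cdot y+\frac\theta r(2|y|^2-r^2)\le h(y)-\theta r$. This is less than $V(x+z)$ if $r$ is small. At real points, $\operatorname{Re}G\le0$.

Apply Lemma 6(b) with $G_n=G(\cdot+x-x_n)$ and $k_n=\lfloor(1-\varepsilon)n\rfloor$. We obtain polynomials $q_n$ of degree at most $(1-\varepsilon)n$, uniformly bounded on $E$, such that
$$q_n(x_n+z/n)\to e^{-i(1-\varepsilon)\xi\cdot z}\quad\text{locally uniformly.}$$

*Localization.* For odd $k$, the function
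$$s_k(\tau)=\frac{\sin(k\arcsin\tau)}{k\tau}\tag{14}$$
is an even polynomial of degree $k-1$. On $[-1,1]$ it satisfies $|s_k(\tau)|\le\min(1,1/|k\tau|)$.

Let $k$ be the largest odd integer not exceeding $\varepsilon n/d$. In ambient coordinates put $\tau^2=\sum_j(Z_j-x_{n,j})^2/(1+\operatorname{diam}E)^2$ and $\beta_n=s_k(\tau)^d$. This is a polynomial of degree at most $\varepsilon n$, and $|\beta_n|\le C_\varepsilon(1+n|Z-x_n|)^{-d}$ on $E$. Locally uniformly,
$$\beta_n(x_n+z/n)\to\beta^\varepsilon(z)=\bigg(\frac{\sin(\varepsilon\sqrt{Q(z)})}{\varepsilon\sqrt{Q(z)}}\bigg)^d,$$
where $Q$ is a positive definite real quadratic form independent of $\varepsilon$.

*Test functions.* Multiply $n^{d/2}\beta_n$ by a fixed linear combination of the plane waves. We get $p_n\in\mathcal P_n$ such that $T_np_n$ converges locally uniformly to any prescribed function
$$\Psi=\beta^\varepsilon\sum_jc_je^{-i\xi_j\cdot z},\qquad\xi_j\in(1-\varepsilon)\operatorname{int}\Omega.$$
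By admissibility and a dyadic decomposition, the region $|Z-x_n|>L/n$ contributes $O(L^{-d})$ to $\|p_n\|_\mu^2$, uniformly in $n$. With vague convergence this gives $\|p_n\|_\mu^2\to f(x)\|\Psi\|_2^2$. Thus
$$\liminf_n\widetilde K_n(z,z)\ge\frac{|\Psi(z)|^2}{f(x)\|\Psi\|_2^2}.\tag{15}$$

Let $\Psi_0(z)=\int\varphi(\xi)e^{-i\xi\cdot z}d\xi$ with $0\ne\varphi\in C_c(\operatorname{int}\Omega)$. For small $\varepsilon$, Riemann sums and dominated convergence extend (15) to $\Psi=\beta^\varepsilon\Psi_0$. Letting $\varepsilon\to0$ extends it to $\Psi_0$. These functions are dense in $PW_\Omega$, so taking the supremum proves the lemma. ∎

**Proof of Theorem 1.** Proposition 9 gives (1). Take $x_n=x$ and $\Omega=\Omega_x$. Lemma 11 and the first part of Lemma 10 give $K_n(x)\asymp n^d$.

If $\mu$ is regular, the second part of Lemma 10 also applies. So $\widetilde K_n(z,z)\to\mathcal K_{\Omega_x}(z,z)/f(x)$ on $\mathbb C^d$. The kernels $\widetilde K_n$ form a normal family of holomorphic functions of $(z,\bar w)$, and such a function is determined by its values for $z=w$. This gives (2). ∎

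**Proof of Theorem 2.** Near $O$ we have $V=V^*$. By Lemma 6(a), Lemma 8 applies to $V_{x,r}$ for each $x\in O$ and small $r$. This gives (1) on $O$ and the continuity of $\Omega_x$.

The preceding argument now shows that $\widetilde K_n\to\mathcal K_{\Omega_x}/f(x)$ for every sequence $x_n\to x\in O$. Since the limit is continuous in $x$, this is locally uniform convergence. ∎

## 7. Proof of Theorem 3

Let $p_n=\gamma_nz^n+\cdots$ be the orthonormal polynomials, with recurrence
$$zp_n=a_{n+1}p_{n+1}+b_{n+1}p_n+a_np_{n-1}.$$
The coefficients are bounded. We use three known results.

* Since $\mu$ has an absolutely continuous part, $\inf a_n>0$ [Do].
* Put $H_j=a_jp_j+ip_{j-1}$. The measure $\mu_j=dt/(\pi|H_j(t)|^2)$ has the same moments as $\mu$ up to order $2j-2$ [S1].
* For a.e. $x$ with $f(x)>0$, writing $\ell_n=1/(f(x)K_n(x))$, we have locally uniformly [ELS]
$$\frac{K_n(x+\ell_nz,\,x+\ell_nw)}{K_n(x)}\to\frac{\sin\pi(z-\bar w)}{\pi(z-\bar w)}.\tag{16}$$

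**The limiting potential.** The Christoffel–Darboux formula reads
$$yK_{n-1}(z)=a_n\operatorname{Im}\big(p_n(z)\overline{p_{n-1}(z)}\big).$$
It implies $|p_n|^2\le K_n\le(1+a_n^2/y^2)|p_n|^2$.

The sequence $\frac1n\log\gamma_n$ is bounded. Along a subsequence of $\mathcal N$ on which it tends to $c$, both $\frac1n\log|p_n|$ and $\frac1{2n}\log K_n$ converge off $\mathbb R$ to
$$U(z)=c+\int\log|z-t|\,d\nu(t).$$
Taking averages over small discs shows that $U\ge0$ and $\limsup\frac1{2n}\log K_n\le U$ everywhere.

Apply (5) to $\frac1n\log^+|p_n|$, with $h=0$, $F=\{f>\kappa\}$ and $r$ fixed, and let $n\to\infty$. For a.e. $x\in F$ we get $\operatorname{avg}_{B(x,r)}U\le C_xr$. So $U=0$ a.e. on $\{f>0\}$. This determines $c$ from $\nu$, so the convergence holds along all of $\mathcal N$.

Let $P_s$ be the Poisson kernel of the upper half-plane. By Fatou's theorem, for a.e. $x$ with $f(x)>0$,
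$$\frac{U(x+iy)}y=\frac\pi y\int_0^y(P_s*\nu)(x)\,ds\to\pi\nu'(x)\qquad(y\downarrow0).\tag{17}$$

**Upper bound.** Lemma 7 applies to $U$. Since $\Delta U=2\pi\nu$, its seminorm is $\pi\nu'(x)|y|$ for a.e. such $x$. Apply Lemma 10 with $h=(\pi\nu'(x)+\varepsilon)|y|$ and let $\varepsilon\to0$. This gives
$$\limsup_{n\in\mathcal N}K_n(x)/n\le\nu'(x)/f(x).$$

**Lower bound.** Fix a Lebesgue point $x$ of $\mu$ where $f(x)>0$, where (16) and (17) hold, and where $K_n(x)\asymp n$. Take any subsequence of $\mathcal N$ along which $\pi f(x)K_n(x)/n\to\sigma\in(0,\infty)$. We must show that $\sigma\ge\pi\nu'(x)$. By (16), for $L\ge1$,
$$\frac1nK_n(x+iL/n)\to\frac{\sinh(2\sigma L)}{2\pi f(x)L}.\tag{18}$$

We bound the left side from below. Let $\Delta=\operatorname{diam}E$. For odd $k\le j$, the polynomial $s_k((t-x)/\Delta)^2$ from (14) has the same integral against $\mu_j$ as against $\mu$. That integral is $O(1/k)$, and the polynomial is at least $4/\pi^2$ for $|t-x|\le\Delta/k$. Since $\mu_j$ has mass one, it follows that $\mu_j(D(x,r))\le Cr$ for all $r\ge1/(2j)$. Hence
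$$(P_s*\log^-|H_j|)(x)\le(P_s*|H_j|^{-2})(x)\le C\qquad\text{for }s\ge1/(2j).\tag{19}$$

The Christoffel–Darboux formula also gives
$$|H_j|^2=a_j^2|p_j|^2+|p_{j-1}|^2+2yK_{j-1}.\tag{20}$$
So $H_j$ has no zeros in the closed upper half-plane, and $\log|H_j|$ is the Poisson integral of its boundary values.

Fix $0<y\le1$ and $0<\varepsilon<\frac12$, and let $(1-\varepsilon)n\le j\le n$. For $s\le y$ we have $P_s\ge(s/y)P_y$. Apply this to $\log^+|H_j|$ with $s=L/n$, and use (19). For large $n$,
$$\log|H_j(x+iL/n)|\ge\frac L{ny}\log|H_j(x+iy)|-C.$$
By (20) and the recurrence, $|H_j(x+iy)|\ge C^{-\varepsilon n-1}|p_n(x+iy)|$. Also $\sum_{j\le n}|H_j|^2\le CK_n$. Summing over our range of $j$ and using (18), we get
$$\frac{\sinh(2\sigma L)}{2\pi f(x)L}\ge\frac\varepsilon C\exp\Big(\frac{2L}y\big(U(x+iy)-C\varepsilon\big)\Big),$$
with $C$ independent of $L$ and $\varepsilon$. Let $L\to\infty$ and then $\varepsilon\to0$. This gives $\sigma\ge U(x+iy)/y$. By (17), $\sigma\ge\pi\nu'(x)$. ∎

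## 8. Proof of Corollary 4

We first claim: *if $u$ is psh near $x\in E$ and $u\le0$ a.e. on $E$ near $x$, then $u(x)\le0$.*

If $E$ has positive upper density at $x$, apply (9) to $u^+$ with $F=E$ and $t=x$. Along a sequence $s\to0$ we get $S(s)\le(1-c)S(4s)$. Since $S(s)\to u^+(x)$, the claim follows.

In the semialgebraic case, this already gives $u\le0$ on the interior of $E$ near $x$. The curve selection lemma provides a real analytic curve $\gamma$ with $\gamma(0)=x$ and $\gamma(s)\in\operatorname{int}E$ for small $s>0$. The function $u^+\circ\gamma$ is subharmonic near $0\in\mathbb C$. An interval is not thin at its endpoint, so $u(x)\le0$.

**Regularity.** The function $(\limsup\frac1{2n}\log K_n)^*$ is psh on $X_{\rm reg}$. By (4) it vanishes a.e. on $E$, and hence everywhere on $E$. Hartogs' lemma gives $\sup_EK_n=e^{o(n)}$, so $\mu$ is regular.

**Continuity.** The claim also gives $V^*=0$ on $E$. Fix $z_0\in X_{\rm reg}$. Choose a polynomial $P$ of degree at most $l$, where $l\ge1$, that vanishes on $X_{\rm sing}$, has $P(z_0)\ne0$, and satisfies $|P|\le1$ on $E$. Put
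$$w=(1-\varepsilon)V^*+\frac\varepsilon l\log|P|,$$
extended by $-\infty$ on $X_{\rm sing}$. This function is upper semicontinuous, and it is subharmonic or identically $-\infty$ on each analytic disc. It is therefore psh on $X$ [FN].

By [CGZ, Theorem A], a psh function on $X$ bounded above by $\log^+|Z|+C$ extends to a psh function on $\mathbb C^m$ bounded above by $(1+\varepsilon)\log^+|Z|+C'$. The Siciak–Zaharjuta theorem then gives $w\le(1+\varepsilon)V$. Letting $\varepsilon\to0$, we get $V^*(z_0)\le V(z_0)$. So $V$ is both upper and lower semicontinuous on $X_{\rm reg}$.

**The three consequences.** For (a), take $X=\{Z_1^2+Z_2^2=1\}$ and write $Z_1+iZ_2=e^{i\theta}$. Then $\mathcal P_n$ consists of the trigonometric polynomials of degree at most $n$, so $K_n=\sum_{k\le2n}|\varphi_k|^2$ on the circle. Here $V=|\operatorname{Im}\theta|$ and $\operatorname{MA}(V)=d\theta/\pi$. Theorem 1 gives $K_n/n\to2/w$ a.e. Monotonicity of the partial sums handles the other parity.

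Part (b) follows from Theorem 2.

For (c), embed $\mathbb C^d$ by
$$z\mapsto\Big(\prod_{j\in J}z_j\Big)_{\emptyset\ne J\subset\{1,\dots,d\}}.$$
The image $X$ is a smooth graph over $\mathbb C^d$. The space $\mathcal P_n$ pulls back exactly to the polynomials of degree at most $n$ in each variable. Thus $K_n=\Lambda^\mu_{\otimes n}$, and Theorem 2 applies. ∎
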